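\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{claim}[lemma]{Claim}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cover}[1]{\widetilde{#1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\smat}[1]{\left(\begin{smallmatrix}#1\end{smallmatrix}\right)}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[The double cover of $GL_3$ and quartic exponential sums]{The double cover of $GL_3$, exceptional representations and quartic exponential sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

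\begin{abstract}
We prove Patterson's conjecture on the sum over the modulus of complete exponential sums, over the rational integers, for all quartic polynomials which are invariant under a reflection. The constant is explicit and the error term saves a power. The main tool is the exceptional representation of the double cover of $GL_3$. Since it is small, its Fourier expansion is a series of Jacobi symbols, and since its constant term has a single exponent, this series exhibits square-root cancellation. The quartic sums appear when the series is integrated along a parabola.
\end{abstract}
\maketitle

Let $f$ be a polynomial with integer coefficients. For an integer $c\geq1$ put
\begin{align*}
S(f,c)=\sum_{x\bmod c}e(f(x)/c),\qquad e(x)=e^{2\pi ix}.
\end{align*}
Patterson \cite{P2,P3} conjectured, mostly on numerical grounds, that $\sum_{c\leq X}S(f,c)$ is asymptotic to a constant multiple of a power of $X$. For a quartic polynomial the predicted exponent is $5/4$, unless $f$ is invariant under a reflection, in which case it is $3/2$ (see also \cite{H}). The estimates of Weil and Hua only bound the sum by $X^{3/2+\eps}$. We settle the second case.

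Call a quartic $f\in\Z[x]$ symmetric if $f(x)=f(x_0-x)$ for some $x_0\in\Q$. Equivalently (Claim~\ref{claim:composition}), $f=f_1\circ f_2$ for polynomials with integer coefficients
\begin{align}\label{eq:f}
f_1(y)=Ay^2+By+C,\qquad f_2(x)=sx^2+rx,\qquad A\ne0,\quad s>0,\quad\gcd(r,s)=1.
\end{align}
Write $|A|=A_1A_2^2$, where $A_1,A_2>0$ and $A_1$ is squarefree.

\begin{theorem}\label{theorem:main}
Let $f\in\Z[x]$ be a symmetric quartic polynomial. For any $\eps>0$,
\begin{align*}
\sum_{c\leq X}S(f,c)=k(f)X^{3/2}+O_{f,\eps}(X^{3/2-1/76+\eps}),\qquad
k(f)=\begin{dcases}\frac{1+i\sgn A}{3\sqrt{A_1}}&A_2\mid B,\\0&\text{otherwise.}\end{dcases}
\end{align*}
\end{theorem}
The proof is completed in Section~\ref{section:application}. For example, $k(x^4+Bx^2)=(1+i)/3$ for every $B$. On the other hand $k(4x^4+x^2)=0$, so for some $f$ the conjectured asymptotic has to be read as an upper bound. We have not optimized the exponent $1/76$. Our method says nothing about quartics which are not symmetric.

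The known approach to such sums converts them into Kloosterman sums on the four-fold cover of $GL_2$, and this cover does not exist over $\Q$. A similar obstruction appeared in the theory of small representations. The representation of $SO_{2n+1}$ of Bump, Friedberg and Ginzburg \cite{BFG} is built from a four-fold cover, and requires $\sqrt{-1}$. Kaplan \cite{Kap} passed to a double cover of a larger group, $GSpin_{2n+1}$, and obtained exceptional representations over any number field. He applied them by means of two properties: the Jacquet modules and constant terms are again built from exceptional representations, and the Fourier coefficients on large orbits vanish.

We use the same two properties, also on a double cover. Our larger group is $GL_3$, and our representation is the exceptional representation of Kazhdan and Patterson \cite{KP}. (By \cite{Kap} Theorem~3 it is, up to a twist, the constant term of the exceptional representation of $GSpin_7$.) The second property yields an explicit Fourier expansion, and the first one bounds it.

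To state the result, define for an odd integer $n>0$ and $z\in\Z$,
\begin{align*}
\lambda(n,z)=\begin{dcases}d\leg{z/d^2}{n/d^2}&\gcd(n,z)=d^2,\ d>0,\\0&\text{$\gcd(n,z)$ is not a square.}\end{dcases}
\end{align*}
For squarefree $n$ this is the Jacobi symbol. For $g\in GL_3(\R)$, let $\nu(g)$ be the length of a shortest nonzero vector in the lattice $\Z^3g$, let $\nu^*(g)$ be the same quantity for the dual lattice, and put $H(g)=(\nu(g)\nu^*(g))^{-1/2}$. For $\Phi\in C_c^{\infty}(\R^2)$ with a Fourier transform $\widehat\Phi$, put
\begin{align*}
\|\Phi\|_{\eps}=\int_{\R^2}|\widehat\Phi(\xi)|(1+|\xi|)^{1+\eps}d\xi.
\end{align*}

\begin{theorem}\label{theorem:theta bound}
Let $\mathcal K\subset\R_{>0}\times\R$ be compact and $\eps>0$. For any smooth $\Phi$ supported in $\mathcal K$, any upper triangular $h\in GL_2(\R)$ with a positive diagonal and any column $u\in\R^2$,
\begin{align*}
\sum_{\substack{v=(n,z)\in\Z^2\\n>0\ \mathrm{odd}}}\lambda(v)e(vu)\Phi(vh)\ \ll_{\mathcal K,\eps}\ (\det h)^{-1/2}\,H\left(\begin{pmatrix}h&u\\0&1\end{pmatrix}\right)^{1+\eps}\|\Phi\|_{\eps}.
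\end{align*}
\end{theorem}
This is proved in Section~\ref{subsection:proof of theta bound}. The sum runs over a region of area about $(\det h)^{-1}$, which may be long and thin. The theorem asserts square-root cancellation unless a certain lattice is degenerate.

Theorem~\ref{theorem:main} is deduced as follows. We count the solutions of $f_2(x)\equiv y\pmod c$ by additive characters, and sort the characters by their conductor $m$. Put $c=mt$. The term $m=1$ is a quadratic Gauss sum and produces the main term. For $m>1$ and large $t$, the reciprocity law for Gauss sums turns the sum over $t$ into a geometric series. For $t$ below roughly $X^{1/3}$ this argument fails, and the cancellation must come from the sum over $m$. We write that sum as an integral of the series of Theorem~\ref{theorem:theta bound} along a parabola, and show that $H$ is small on average there.

The closest earlier work is that of Herman \cite{H}. He obtained an asymptotic formula for a sum of quartic exponential sums over the field of eighth roots of unity, using a Kuznetsov formula on the four-fold cover of $GL_2$. Before that, Livn\'e and Patterson \cite{LP} treated cubic sums over the Eisenstein integers, using the identity of Duke and Iwaniec \cite{DI}; see also Louvel \cite{Lo}. For monomials the sums reduce to Gauss sums, and were studied by Patterson \cite{P1}. To our knowledge, the conjecture was not known over $\Z$ for any quartic polynomial with three distinct critical points. It is unrelated to the conjecture of Patterson on Gauss sums at primes, for which see \cite{DR}.

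Several ingredients are taken from elsewhere. The exceptional representation of $GL_3$ and its Fourier expansion were used by Patterson and Piatetski-Shapiro \cite{PPS} and by Bump and Ginzburg \cite{BG} to study the symmetric square $L$-function. Flicker, Kazhdan and Savin \cite{FKS} gave a local model. The relation between $\lambda$ and quadratic congruences is classical (see Zagier \cite{Z}), and sums of Jacobi symbols over boxes, without an additive twist, were evaluated in \cite{CFS}. Bounding a theta series by a height on a space of lattices is a standard method, see e.g.\ Marklof and Welsh \cite{MaW}.

The idea that a small representation produces complete exponential sums, when restricted to a principal $SL_2$, appears in the work of Mao and Rallis \cite{MR} on the period of Ginzburg, Rallis and Soudry \cite{GRS}. There the representation is the Weil representation of $Sp_4$ and the sums are cubic. Our parabola is the unipotent subgroup of a principal $SL_2$ of $GL_3$. It is also the curve studied by Elkies and McMullen \cite{EM}.

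\tableofcontents

\section{Preliminaries}\label{section:preliminaries}

\subsection{The groups}\label{subsection:groups}
Let $\A$ be the ring of ad\`eles of $\Q$, and $\psi$ be the character of $\Q\backslash\A$ whose real component is $e(x)$. Put $G=GL_3$. Let $T_3$ be the diagonal torus, $N_3$ be the group of upper triangular unipotent matrices, and $x_{ij}(b)$ be the elementary matrices. For a column $\xi$ of length $2$ put $u(\xi)=\smat{I_2&\xi\\0&1}$, and let $U$ be the group of these matrices. Let $U'$ be the group generated by $x_{12}$ and $x_{13}$. We embed $GL_2$ in the top left corner of $G$.

Let $\cover G(\A)$ be the double cover of \cite{KP}, with the twisting parameter $0$. It splits over $G(\Q)$, over $N_3(\A)$, and over $K_p=G(\Z_p)$ for odd $p$. The group $B^+$ of real upper triangular matrices with a positive diagonal is connected and simply connected, so it lifts uniquely. We identify these groups with their lifts.

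At each place, the preimage of $SL_2$ is its nontrivial double cover. We use the coordinates $(\gamma,\pm1)$ of Kubota \cite{Ku} on it. The cocycle is the Hilbert symbol
\begin{align}\label{eq:cocycle}
\left(\frac{\mathbf x(\gamma\gamma')}{\mathbf x(\gamma)},\frac{\mathbf x(\gamma\gamma')}{\mathbf x(\gamma')}\right),\qquad
\mathbf x\begin{pmatrix}*&*\\n&z\end{pmatrix}=\begin{cases}n&n\ne0,\\z&n=0.\end{cases}
\end{align}
The following facts are standard. The splittings in them are unique, hence agree with the ones above.
\begin{enumerate}[leftmargin=*]
\item The lift of $x_{12}(b)$ is $(x_{12}(b),1)$. The lift of $\gamma\in SL_2(\Q)$ is the product of $(\gamma,1)$ over all places.
\item Let $p$ be odd and let $\gamma\in SL_2(\Z_p)$ have a bottom row $(n,z)$ with $n\ne0$. The lift of $\gamma$ to $K_p$ is $(\gamma,\leg zp^{\ord_pn})$. Here the sign is $1$ if $n$ is a unit.
\item The map $\gamma\mapsto(\gamma,1)$ is continuous on the open set $n\ne0$.
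\end{enumerate}
For a row $v=(n,z)$ with $n\ne0$, put $\gamma_v=\smat{0&-1/n\\n&z}$.

\subsection{Properties of the height}\label{subsection:height}
The function $H$ is invariant under scalars, and on the left under $GL_3(\Z)$. Directly from the definition,
\begin{align}
H(gg')&\leq(\|g'\|\,\|g'^{-1}\|)^{1/2}H(g),\label{eq:height right}\\
H(Rg)&\leq M\,H(g)\qquad\text{if $MR$ and $MR^{-1}$ are integral, $M>0$.}\label{eq:height left}
\end{align}
Here $\|\cdot\|$ is the operator norm. In particular $H(gu(\xi))\leq(1+|\xi|)H(g)$. If $g$ lies in a Siegel set and its torus part is $\diag(t_1,t_2,t_3)$, then $\nu(g)\asymp t_3$ and $\nu^*(g)\asymp t_1^{-1}$. Thus
\begin{align}\label{eq:height Siegel}
H(g)\asymp(t_1/t_3)^{1/2}=\delta(\diag(t_1,t_2,t_3))^{1/4},
\end{align}
where $\delta$ is the modulus character of the Borel subgroup.

\subsection{Further notation and exponential sums}\label{subsection:sums}
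The number $\eps>0$ is arbitrarily small and may change from line to line. Implied constants may depend on $f$ and $\eps$. For an integer $c$, let $c_{\square}$ be the product of the prime powers $p^k\,\|\,c$ with $k\geq2$.

\begin{claim}\label{claim:composition}
A symmetric quartic $f\in\Z[x]$ can be written in the form \eqref{eq:f}.
\end{claim}
\begin{proof}
Write $-x_0=r/s$ in lowest terms. The polynomials invariant under $x\mapsto x_0-x$ form the ring $\Q[f_2]$, so $f=f_1\circ f_2$ with $f_1\in\Q[y]$ quadratic. Suppose that $p$ divides a denominator of $f_1$. A suitable multiple $p^kf_1$, $k>0$, is then nonzero modulo $p$ while its composition with $f_2$ is zero. This is impossible, because $f_2$ is not constant modulo $p$.
\end{proof}

\begin{claim}\label{claim:Weil Hua}
If $P\in\Z[x]$ is a quartic with a leading coefficient $a$, then $S(P,c)\ll_{a,\eps}c^{1/2+\eps}c_{\square}^{1/4}$.
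\end{claim}
\begin{proof}
The sum is a product over $p^k\,\|\,c$ of sums $S(bP,p^k)$ with $p\nmid b$. For $k=1$ and $p\nmid2a$, the bound of Weil \cite{We} is $3\sqrt p$. In all cases the bound of Hua (\cite{V} Theorem~7.1) is $O_{a,\eps}(p^{k(3/4+\eps)})$.
\end{proof}

There are $O(x^{1/2})$ squarefull integers up to $x$. Summing over the value of $c_{\square}$, we get for $1\leq Z\ll X$ and $D\geq1$,
\begin{align}\label{eq:squarefull}
\sum_{|c-X|\leq Z}c_{\square}^{1/4}\ll Z+X^{3/4},\qquad\sum_{c\leq X,\ c_{\square}>D}c_{\square}^{1/4}\ll XD^{-1/4}.
\end{align}
We will also use the elementary bound
\begin{align}\label{eq:roots}
\#\{x\bmod n:x^2\equiv z\ (\mathrm{mod}\ n)\}\ll n^{\eps}\gcd(n,z)^{1/2},
\end{align}
and the reciprocity law for Gauss sums (\cite{BEW} Theorem~1.2.2): for integers $A\ne0$, $b$ and $c\geq1$,
\begin{align}\label{eq:reciprocity}
\sum_{y\bmod c}e\left(\frac{Ay^2+by}c\right)=\kappa_A\sqrt c\sum_{j\bmod2A}e\left(-\frac{(b+cj)^2}{4Ac}\right),\qquad\kappa_A=\frac{1+i\sgn A}{2\sqrt{|A|}}.
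\end{align}

\section{Local theory}\label{section:local}
Throughout this section $p$ is an odd prime.

\subsection{The exceptional representation}
Let $\Theta_p$ be the exceptional representation of $\cover G(\Q_p)$ of \cite{KP}, attached to an unramified exceptional character which is trivial on the squares in the center. Let $Mp'$ be the preimage of the bottom right copy of $SL_2(\Q_p)$. For $a\in\Q_p^*$, let $\omega_a$ be the even Weil representation of $Mp'$. It acts on the even Schwartz functions $\varphi(x)$ on $\Q_p$, and $x_{23}(b)$ acts by multiplication by $\psi(abx^2)$. Jacquet modules are not normalized. We quote the following results.

\begin{proposition}\label{proposition:local facts}
\begin{enumerate}[leftmargin=*]
\item\label{item:unramified} $\Theta_p$ is irreducible and has a nonzero $K_p$-fixed vector $\phi_p$ \textup{(\cite{KP} Section~I.2)}.
\item\label{item:small} $\Theta_p$ has no nonzero Whittaker functional \textup{(\cite{KP} Section~I.3)}.
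\item\label{item:periodicity} The element $(\diag(a^2,a^{-2}),1)$ acts on the Jacquet module of $\Theta_p$ along $N_3$ by $|a|_p$ \textup{(\cite{KP} Theorem~I.2.9)}.
\item\label{item:Jacquet} The Jacquet module of $\Theta_p$ along $U'$ is, as a representation of $Mp'$, a direct sum of representations $\omega_a$ \textup{(\cite{Kab} Theorem~5.1, and \cite{GP} for the exceptional representation of $GL_2$)}.
\end{enumerate}
\end{proposition}

\subsection{The unramified semi-Whittaker function}
A semi-Whittaker functional is a linear form $\ell$ on $\Theta_p$ such that $\ell(x\phi)=\psi(x_{2,3})\ell(\phi)$ for all $x\in N_3(\Q_p)$ and $\phi\in\Theta_p$, where $x_{2,3}$ is the $(2,3)$-th entry of $x$. For $v=(n,z)\in\Q_p^2$ with $n\ne0$, write $v=p^k(n',z')$ where $(n',z')\in\Z_p^2$ is primitive, and put
\begin{align*}
\lambda_p(v)=\begin{dcases}p^{k/2}\leg{z'}p^{\ord_pn'}&\text{$k\geq0$ is even,}\\0&\text{otherwise.}\end{dcases}
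\end{align*}
If $n>0$ is an odd integer and $z\in\Z$, then $\prod_{p>2}\lambda_p(n,z)=\lambda(n,z)$. The next formula is essentially known (\cite{PPS,BG}). We include a proof because we need the exact signs.

\begin{lemma}\label{lemma:unramified}
Let $\ell$ be a semi-Whittaker functional. For any $\gamma\in SL_2(\Q_p)$, $\ell((\gamma,1)\phi_p)$ is equal to $\ell(\phi_p)$ multiplied by a scalar independent of $\ell$. For $\gamma=\gamma_v$ the scalar is $\lambda_p(v)$.
\end{lemma}
\begin{proof}
Put $\eta_k=(\diag(p^{-k},p^k),1)$. We first show
\begin{align}\label{eq:torus values}
\ell(\eta_k\phi_p)=\begin{cases}p^{k/2}\ell(\phi_p)&\text{$k\geq0$ is even,}\\0&\text{otherwise.}\end{cases}
\end{align}
The functional $\ell\circ\eta_k$ factors through the Jacquet module $J$ along $U'$, and transforms under $x_{23}(b)$ by $\psi(p^kb)$. Since $x_{23}(\Z_p)$ fixes $\phi_p$, \eqref{eq:torus values} holds for $k<0$.

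By Proposition~\ref{proposition:local facts}~\eqref{item:Jacquet}, $J=\bigoplus_a\omega_a\otimes M_a$. Here $a$ runs over representatives of valuation $0$ or $1$ for the square classes, and the $M_a$ are multiplicity spaces. The representation $\omega_a$ has an $SL_2(\Z_p)$-fixed vector only if $a$ is a unit, and then the fixed vectors are the multiples of $1_{\Z_p}$. Hence the image of $\phi_p$ in $J$ is a sum of vectors $1_{\Z_p}\otimes m_a$ with $a$ a unit. A functional transforming by $\psi(p^kb)$ vanishes on $\omega_a$ unless $a\in p^k\Q_p^{*2}$. This proves \eqref{eq:torus values} for odd $k$. It also shows that $\ell$ is supported on the summand $a=1$, where it has the form $\varphi\otimes m\mapsto\varphi(1)\ell_1(m)$.

We have $\diag(p^{-2},p^2,1)=\diag(p^{-2},p,p)\diag(1,p,p^{-1})$. A lift of the first factor commutes with $Mp'$, because $SL_2(\Q_p)$ is perfect. Therefore $\eta_2$ acts on $\omega_1\otimes M_1$ by
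\begin{align*}
\varphi(x)\otimes m\mapsto\varphi(px)\otimes Em,
\end{align*}
for some operator $E$. Evaluation at $x=0$ identifies $M_1$ with a summand of the Jacquet module along $N_3$. By Proposition~\ref{proposition:local facts}~\eqref{item:periodicity}, $E$ is the scalar $p$. Since $\eta_{2j}=\eta_2^j$, we obtain for $j\geq0$,
$\ell(\eta_{2j}\phi_p)=p^j1_{\Z_p}(p^j)\ell_1(m_1)=p^j\ell(\phi_p)$.

The first assertion now follows from the Iwasawa decomposition. For the second, choose $\gamma'\in SL_2(\Z_p)$ with a bottom row $(n',z')$. Then $(\gamma_v,1)=\pm x_{12}(b)\eta_k(\gamma',1)$ for some $b$, and by \eqref{eq:cocycle} the sign is $+$ when $k$ is even. By Section~\ref{subsection:groups}, $(\gamma',1)\phi_p=\leg{z'}p^{\ord_pn'}\phi_p$.
\end{proof}

\subsection{Square roots}
The same coefficients count square roots. Let $R_n(z)$ be the left-hand side of \eqref{eq:roots}.
\begin{claim}\label{claim:square roots}
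For $k\geq1$ and $z\in\Z$, $R_{p^k}(z)=\lambda(p^k,z)+\lambda(p^{k-1},z)$.
\end{claim}
\begin{proof}
Put $l=\ord_pz$. If $k\leq l$, then $R_{p^k}(z)=p^{\lfloor k/2\rfloor}$, while $\lambda(p^k,z)$ is $p^{k/2}$ for even $k$ and $0$ for odd $k$. If $k>l$ and $l$ is odd, all three terms vanish. If $k>l$ and $l$ is even, put $\chi=\leg{z/p^l}p$. Then $R_{p^k}(z)=p^{l/2}(1+\chi)$, and $\lambda(p^j,z)=p^{l/2}\chi^{j-l}$ for all $j\geq l$.
\end{proof}

\section{Global theory}\label{section:global}

\subsection{The global exceptional representation}
By \cite{KP} (Theorems~II.1.4 and II.2.1), the residues of an Eisenstein series on the Borel subgroup span an irreducible genuine automorphic representation $\Theta$ of $\cover G(\A)$, whose component at each odd $p$ is $\Theta_p$. An automorphic form $\theta$ in $\Theta$ has no cuspidal component along a standard parabolic subgroup other than the Borel subgroup. Its constant term along $N_3$ satisfies
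\begin{align}\label{eq:constant term}
\theta^{N_3}(tg)=\delta(t)^{1/4}\theta^{N_3}(g),\qquad t\in T_3(\R)\cap B^+.
\end{align}

\begin{claim}\label{claim:growth}
Let $\theta\in\Theta$. Then $\theta(g)\ll_{\theta,\eps}H(g)^{1+\eps}$ for $g\in\cover G(\R)$. Moreover, for a real $a>0$ and $g\in\cover G(\A)$, $\theta^{U'}(\diag(a,1,1)g)=a^{1/2}\theta^{U'}(g)$.
\end{claim}
\begin{proof}
On a Siegel set an automorphic form is bounded, up to powers of a logarithm, by the absolute values of its cuspidal exponents (\cite{MW} Lemma~I.4.1, which applies to covering groups). The first assertion follows from this, \eqref{eq:constant term} and \eqref{eq:height Siegel}. By \eqref{eq:constant term}, the difference between the two sides of the second assertion has no nonzero cuspidal component. It is therefore zero (\cite{MW} Section~I.3).
\end{proof}

Put $\A_0=\R\times\Q_2$. Fix a nonzero $\theta_0\in\Theta$ which is invariant under $K_p$ for all odd $p$. Let $\mathcal V$ be the set of its right translates by $\cover G(\A_0)$. By \eqref{eq:height right}, Claim~\ref{claim:growth} holds for every $\theta\in\mathcal V$.

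\subsection{The Fourier expansion}
For $\theta\in\mathcal V$ and a row $v\in\Q^2$, define
\begin{align*}
\theta_v(g)=\int_{(\Q\backslash\A)^2}\theta(u(\xi)g)\psi(-v\xi)d\xi,\qquad W=\theta_{(0,1)}.
\end{align*}
Then $\theta=\sum_v\theta_v$ with absolute convergence. If $v$ is the bottom row of $\gamma\in SL_2(\Q)$, then $\theta_v(g)=W(\gamma g)$.

Expand $W$ along $x_{12}$. The nonconstant terms are Whittaker coefficients, which vanish by Proposition~\ref{proposition:local facts}~\eqref{item:small}. Hence $W$ is invariant on the left under $U'(\A)$, and is a Fourier coefficient of $\theta^{U'}$. In particular it defines a semi-Whittaker functional at each odd $p$, and by Claim~\ref{claim:growth},
\begin{align}\label{eq:W scaling}
W(\diag(a,1,1)g)=a^{1/2}W(g),\qquad a\in\R_{>0}.
\end{align}
For $v_\infty\in\R_{>0}\times\R$ and $v_2\in\Q_2^*\times\Q_2$, put
\begin{align*}
\Psi_\theta(v_\infty,v_2)=W\big((\gamma_{v_\infty},1)_\infty(\gamma_{v_2},1)_2\big).
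\end{align*}
This function is smooth in $v_\infty$. It is locally constant in $v_2$, uniformly in $v_\infty$.

\begin{proposition}\label{proposition:expansion}
Let $\theta\in\mathcal V$ and $g=\smat{h&u\\0&1}\in B^+$. For $v=(n,z)\in\Q^2$ with $n>0$,
\begin{align*}
\theta_v(g)=(\det h)^{1/2}e(vu)\Psi_\theta(vh,v)\prod_{p>2}\lambda_p(v).
\end{align*}
Furthermore, for any $(v_\infty,v_2)$ there is $\theta\in\mathcal V$ with $\Psi_\theta(v_\infty,v_2)\ne0$.
\end{proposition}
\begin{proof}
We have $\theta_v(g)=e(vu)W(\gamma_vh)$. For almost all $p$, $(\gamma_v,1)_p\in K_p$. Applying Lemma~\ref{lemma:unramified} at the remaining odd primes gives
\begin{align*}
W(\gamma_vh)=W\big((\gamma_v,1)_\infty h\,(\gamma_v,1)_2\big)\prod_{p>2}\lambda_p(v).
\end{align*}
In $GL_2(\R)$, $\gamma_vh=x_{12}(b)\diag(\det h,1)\gamma_{vh}$ for some $b$ depending continuously on $h$. The same identity holds for the lifts, because both sides are continuous in $h$ and agree at $h=I_2$. The formula now follows from \eqref{eq:W scaling}.

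For the last assertion, it is enough to show that for $\theta=\theta_0$, $W$ does not vanish on $\cover G(\A_0)$. Suppose that it does. By the first assertion of Lemma~\ref{lemma:unramified}, $\theta_v$ vanishes on $\cover G(\A_0)$ for all $v\ne0$. Then the restriction of $\theta$ to $\cover G(\A_0)$ is invariant on the left under $U(\R)$. It is also invariant, up to a sign, under the permutation matrices, hence it is invariant under all the real root subgroups. These generate the connected double cover of $SL_3(\R)$. As $\theta$ is genuine, it vanishes on $\cover G(\A_0)$. But $G(\A)=G(\Q)G(\A_0)\prod_{p>2}K_p$, so $\theta=0$, a contradiction.
\end{proof}

\subsection{Sums of Jacobi symbols}\label{subsection:proof of theta bound}
\begin{proof}[Proof of Theorem~\ref{theorem:theta bound}]
Put $\mathcal K_2=\Z_2^*\times\Z_2$. By Proposition~\ref{proposition:expansion} and compactness, there are finitely many triples $(\theta_i,\chi_i,\varphi_i)$ with the following properties. We have $\theta_i\in\mathcal V$ and $\chi_i\in C_c^\infty(\R_{>0}\times\R)$, and $\varphi_i$ is the characteristic function of a ball in $\mathcal K_2$. On $\mathcal K\times\mathcal K_2$, $\sum_i\chi_i\otimes\varphi_i=1$. On the support of $\chi_i\otimes\varphi_i$, $\Psi_{\theta_i}(v_\infty,v_2)$ is a nowhere vanishing function $\Psi_i(v_\infty)$ of $v_\infty$ alone.

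Put $\Phi_i=\Phi\chi_i/\Psi_i$. Since $\chi_i/\Psi_i$ is a fixed element of $C_c^\infty(\R^2)$, $\|\Phi_i\|_\eps\ll\|\Phi\|_\eps$. For $g=\smat{h&u\\0&1}$ consider
\begin{align*}
\mathcal I_i=\int_{\Q_2^2}\int_{\R^2}\theta_i(g\,u(\xi)u(\xi_2))\widehat{\Phi_i}(\xi)\widehat{\varphi_i}(\xi_2)\,d\xi\,d\xi_2.
\end{align*}
The function $\widehat{\varphi_i}$ has compact support, so only finitely many translates of $\theta_i$ by $u(\xi_2)$ occur. Claim~\ref{claim:growth} and \eqref{eq:height right} give $\mathcal I_i\ll H(g)^{1+\eps}\|\Phi\|_\eps$.

On the other hand, translating $g$ on the right by $u(\xi)u(\xi_2)$ multiplies $(\theta_i)_v(g)$ by $e(vh\xi)\psi(v\xi_2)$. By Fourier inversion,
\begin{align*}
\mathcal I_i=\sum_{v\in\Q^2}(\theta_i)_v(g)\Phi_i(vh)\varphi_i(v).
\end{align*}
Only $v=(n,z)$ with $n>0$ and $v\in\mathcal K_2$ contribute. For these, $\prod_{p>2}\lambda_p(v)$ vanishes unless $v\in\Z^2$, and then it equals $\lambda(v)$. By Proposition~\ref{proposition:expansion}, $\sum_i\mathcal I_i$ is the sum in the theorem multiplied by $(\det h)^{1/2}$.
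\end{proof}

\subsection{The height along a parabola}
Let $A$ be a fixed nonzero integer, $X\geq2$ and $Y=X^{1/2}$. For an integer $q\geq1$ and $x\in\R$ put
\begin{align}\label{eq:parabola}
g_x=\begin{pmatrix}q&&\\&1&\\&&1\end{pmatrix}\begin{pmatrix}1&x&-Ax^2\\&1&-2Ax\\&&1\end{pmatrix}\begin{pmatrix}X^{-1}&&\\&Y^{-1}&\\&&1\end{pmatrix}.
\end{align}
It is essential that the next bound is uniform in $q$.

\begin{lemma}\label{lemma:parabola}
If $q\leq Y$, then $\int_0^1H(g_x)^{1+\eps}dx\ll X^{2\eps}$.
\end{lemma}
\begin{proof}
For a polynomial $P=ax^2+bx+c$ put $\|P\|_x=\max(Y|P(x)|,|P'(x)|,2|a|/Y)$. For $j=1,2$, let $\nu_j(x)$ be the minimum of $\|P\|_x$ over the nonzero $P\in\Z[x]$ of degree at most $2$ with $q\mid a$ and $q^{j-1}\mid b$. Note that $\nu_j(x)\geq1/Y$.

The length of the row $(k,l,m)Yg_x$ is $\asymp\|P\|_x$ with $P=-Aqkx^2-2Alx+m$. The length of the column $(Yg_x)^{-1}\,{}^t(k,l,m)$ is $\asymp q^{-1}\|P\|_x$ with $P=-Aqmx^2-qlx+k$. Therefore
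\begin{align*}
H(g_x)\ll\left(\frac q{\nu_1(x)\nu_2(x)}\right)^{1/2}\leq\frac{q^{1/3}}{\nu_1(x)}+\frac{q^{2/3}}{\nu_2(x)}.
\end{align*}
In particular $H(g_x)\ll X$. By a dyadic decomposition, the lemma follows from the next claim.

\begin{claim}\label{claim:measure}
For $0<\eta\leq q^{j/3}$, the measure of $\{x\in[0,1]:\nu_j(x)\leq\eta\}$ is $O(X^\eps\eta q^{-j/3})$.
\end{claim}
Assume that $\|P\|_x\leq\eta$ for some $x\in[0,1]$. Since $\eta<Y$, $P$ is not constant. Put $q'=q^{j-1}$.

If $a=0$, then $0<|b|\leq\eta$ and $bx$ is within $\eta/Y$ of an integer. There are $O(\eta/q')$ values of $b$, and the total measure is $\ll\eta^2/(q'Y)\leq\eta^2q^{-j}$. This is admissible.

Assume $a\ne0$. Then $\eta\leq q\leq|a|\leq\eta Y$, and $|b|\leq2|a|+\eta\leq3|a|$. The discriminant $\Delta=b^2-4ac$ equals $P'(x)^2-4aP(x)$, so $|\Delta|\leq3\eta^2$.

Consider the polynomials with $\Delta\ne0$. For each of them, the set where $|P(x)|\leq\eta/Y$ has measure $O(\eta Y^{-1}|\Delta|^{-1/2})$. Fix $a$ and write $a=q'\alpha$, $b=q'\beta$ and $d=\gcd(q',\alpha)$. Then $\Delta=q'd\Delta'$ for an integer $\Delta'$, and
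\begin{align*}
(q'/d)\beta^2\equiv\Delta'\pmod{\alpha/d},\qquad|\beta|\leq3|\alpha|.
\end{align*}
Since $q'/d$ is prime to $\alpha/d$, \eqref{eq:roots} shows that there are $O(dX^\eps\gcd(\Delta',\alpha/d)^{1/2})$ values of $\beta$ for a given $\Delta'$. The coefficient $c$ is determined by $a,b$ and $\Delta$. Summing over $\Delta'$, we find $O(X^\eps Z/q')$ pairs $(b,c)$ with $0<|\Delta|\leq Z$. Summing dyadically over $Z\ll\eta^2$, each $a$ contributes $O(X^\eps\eta^2/(q'Y))$. There are $O(\eta Y/q)$ values of $a$, so the total is $O(X^\eps\eta^3q^{-j})$, which is again admissible.

Finally assume $\Delta=0$. Then $P=k(lx-m)^2$ for integers $k\ne0$, $l\geq1$ and $m$, where $\gcd(l,m)=1$, $|m|\ll l$ and $|k|l^2\leq\eta Y$. The set where $|P(x)|\leq\eta/Y$ has measure $O(l^{-1}(\eta/(|k|Y))^{1/2})$, and summing over $m$ removes the factor $l^{-1}$. Put $d=q/\gcd(q,k)$. If $j=1$, then $d\mid l^2$. If $j=2$, $q$ divides both $kl^2$ and $2klm$, so $d\mid2l$. In both cases $l$ is a multiple of an integer $\gg d^{j/2}$ which depends only on $d$. Hence there are $O((\eta Y/|k|)^{1/2}d^{-j/2})$ values of $l$. Since $k$ is a multiple of $q/d$, the total measure is
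\begin{align*}
\ll\sum_{d\mid q}\ \sum_{\substack{0<k\leq\eta Y\\(q/d)\mid k}}\frac\eta{k\,d^{j/2}}\ll X^\eps\eta q^{-j/2}.
\end{align*}
This proves the claim and the lemma.
\end{proof}

\section{Application - quartic exponential sums}\label{section:application}
Let $f=f_1\circ f_2$ be as in \eqref{eq:f}. Since $e(C/c)=1+O(1/c)$, Claim~\ref{claim:Weil Hua} and \eqref{eq:squarefull} show that changing $C$ changes the sum in Theorem~\ref{theorem:main} by $O(X^{1/2+\eps})$. We assume $C=0$.

\subsection{Decomposition by the conductor}
For a function $b$ on $\Z$ which is periodic modulo $c$, put
\begin{align*}
\mathcal S(b,c)=\sum_{y\bmod c}b(y)e(f_1(y)/c).
\end{align*}
Let $\rho_c(y)$ be the number of solutions of $f_2(x)\equiv y\pmod c$, so that $S(f,c)=\mathcal S(\rho_c,c)$. By the orthogonality of additive characters, $\rho_c=\sum_{m\mid c}\rho_m^*$, where
\begin{align}\label{eq:rho star}
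\rho_m^*(y)=\sum_{\substack{k\bmod m\\\gcd(k,m)=1}}\tau(k/m)e(ky/m),\qquad\tau(k/m)=\frac1m\sum_{x\bmod m}e(-kf_2(x)/m).
\end{align}
The usual estimate for a quadratic Gauss sum gives $|\tau(k/m)|\leq(2s/m)^{1/2}$. Since $\rho_1^*=1$,
\begin{align}\label{eq:decomposition}
S(f,c)=S(f_1,c)+\sum_{c=mt,\ m>1}\mathcal S(\rho_m^*,c).
\end{align}

For a fixed $y$, both $\rho_m(y)$ and $\rho_m^*(y)$ are multiplicative in $m$. Put $\sigma=4s$. If $\gcd(n,2s)=1$, completing the square gives $\rho_n(y)=R_n(\sigma y+r^2)$. Also $\lambda(n,z)$ is multiplicative in $n$. Claim~\ref{claim:square roots} therefore implies
\begin{align}\label{eq:lambda and rho}
\lambda(n,\sigma y+r^2)=\sum_{d^2\mid n}\rho^*_{n/d^2}(y)\qquad(\gcd(n,2s)=1).
\end{align}
Let $m_0$ always denote a positive integer whose prime factors divide $2s$. For $\gcd(n,2s)=1$ put
\begin{align*}
b_{m_0,n}(y)=\rho_{m_0}^*(y)\lambda(n,\sigma y+r^2).
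\end{align*}
By \eqref{eq:lambda and rho} and M\"obius inversion,
\begin{align}\label{eq:inversion}
\rho_m^*=\sum_{\substack{m=m_0d^2n\\\gcd(dn,2s)=1}}\mu(d)b_{m_0,n}.
\end{align}

\begin{claim}\label{claim:trivial bound}
If $m_0n\mid c$, then $\mathcal S(b_{m_0,n},c)\ll c^{1/2+\eps}c_{\square}^{1/4}$.
\end{claim}
\begin{proof}
By \eqref{eq:lambda and rho}, $b_{m_0,n}$ is a sum of $O(c^\eps)$ functions $\pm\rho_m$ with $m\mid c$. For such $m$,
\begin{align*}
\mathcal S(\rho_m,c)=\frac mc\sum_{z\bmod c/m}\ \sum_{x\bmod c}e\left(\frac{f_1(f_2(x)+mz)}c\right).
\end{align*}
The inner sum is attached to a quartic with a leading coefficient $As^2$. Apply Claim~\ref{claim:Weil Hua}.
\end{proof}

\subsection{The asymptotic formula}
Fix a smooth function $V\geq0$ supported in $[-1/2,1/2]$ with $\int V=1$. For $1\leq L\leq X$, let $w$ be the convolution of the characteristic function of $[1,2]$ with $x\mapsto LV(Lx)$. The theorem rests on the following two propositions.

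\begin{proposition}\label{proposition:large t}
We have $\sum_{c\leq X}S(f_1,c)=k(f)X^{3/2}+O(X^{1/2})$. If $m>1$ and $I$ is an interval contained in $[1,2X/m]$,
\begin{align*}
\sum_{t\in I}\mathcal S(\rho_m^*,mt)\ll X^{1/2}m^{1/2+\eps}.
\end{align*}
\end{proposition}

\begin{proposition}\label{proposition:small t}
If $m_0\mid q$ and $q\leq X^{1/2}$,
\begin{align*}
\sum_{\gcd(n,2s)=1}w(qn/X)\,\mathcal S(b_{m_0,n},qn)\ll X^{5/4+\eps}L\,m_0^{3/2}q^{-1/2}.
\end{align*}
\end{proposition}

Assuming these for the moment, we finish the argument.

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
By \eqref{eq:decomposition}, the first part of Proposition~\ref{proposition:large t} and a dyadic decomposition, it is enough to show
\begin{align}\label{eq:goal}
\sum_{\substack{X<mt\leq2X\\m>1}}\mathcal S(\rho_m^*,mt)\ll X^{113/76+\eps}.
\end{align}
Put
\begin{align*}
T=X^{13/38},\qquad D=X^{1/19},\qquad L=X^{1/76}.
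\end{align*}
By Proposition~\ref{proposition:large t}, the terms with $t>T$ contribute
\begin{align*}
\ll\sum_{m\leq2X/T}X^{1/2}m^{1/2+\eps}\ll X^{2+\eps}T^{-3/2}=X^{113/76+\eps}.
\end{align*}
For $t\leq T$ the condition $m>1$ is automatic. By \eqref{eq:inversion}, these terms give
\begin{align*}
\sum_{t\leq T}\ \sum_{m_0}\ \sum_{\gcd(d,2s)=1}\mu(d)\sum_{\substack{\gcd(n,2s)=1\\X<qn\leq2X}}\mathcal S(b_{m_0,n},qn),\qquad q=tm_0d^2.
\end{align*}
Each modulus $c=qn$ occurs $O(X^\eps)$ times, and $c_{\square}\geq m_0d^2/(2s)$. By Claim~\ref{claim:trivial bound} and \eqref{eq:squarefull}, we may discard the terms with $m_0d^2>D$, at a cost of $O(X^{3/2+\eps}D^{-1/4})$. For the same reason we may replace the condition $X<qn\leq2X$ by the weight $w(qn/X)$, at a cost of $O(X^{3/2+\eps}L^{-1}+X^{5/4+\eps})$. Both costs are $O(X^{113/76+\eps})$.

Now $q\leq TD<X^{1/2}$, so Proposition~\ref{proposition:small t} applies. There are $O(X^\eps)$ values of $m_0\leq D$. The remaining sum is
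\begin{align*}
\ll X^{5/4+\eps}L\sum_{t\leq T}\ \sum_{m_0d^2\leq D}\frac{m_0}{t^{1/2}d}\ll X^{5/4+\eps}L\,T^{1/2}D=X^{113/76+\eps}.
\end{align*}
This proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition:large t}]
Let $m\geq1$ and $c=mt$. Insert \eqref{eq:rho star} into $\mathcal S(\rho_m^*,c)$ and apply \eqref{eq:reciprocity} with $b=B+kt$. Then $b+cj=B+tK$ with $K=k+mj$, and we obtain
\begin{align}\label{eq:dual sum}
\mathcal S(\rho_m^*,c)=\kappa_A\sqrt c\,e\left(-\frac{B^2}{4Ac}\right)\sum_{\substack{K\bmod2Am\\\gcd(K,m)=1}}\tau(K/m)\,e\left(-\frac{BK}{2Am}\right)e\left(-\frac{tK^2}{4Am}\right).
\end{align}
The function $\sqrt c\,e(-B^2/(4Ac))$ has a supremum and a total variation $O(X^{1/2})$ on $[1,2X]$. By partial summation, a term with $4Am\nmid K^2$ contributes to the sum over $t$
\begin{align}\label{eq:geometric series}
\ll X^{1/2}m^{-1/2}\left\|\frac{K^2}{4Am}\right\|^{-1},
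\end{align}
where $\|\cdot\|$ is now the distance to the nearest integer.

If $m>1$, then $4Am\nmid K^2$ for all $K$, because $K$ is prime to $m$. By \eqref{eq:roots}, each residue class modulo $4Am$ is equal to $K^2$ for $O(m^\eps)$ values of $K$. Summing \eqref{eq:geometric series} over $K$ gives $O(X^{1/2}m^{1/2+\eps})$, which is the second assertion.

If $m=1$, the left-hand side of \eqref{eq:dual sum} is $S(f_1,c)$. The terms with $4A\nmid K^2$ contribute $O(X^{1/2})$. The others are $K=2A_1A_2j$ with $j$ modulo $A_2$, and they contribute
\begin{align*}
\frac23\kappa_AX^{3/2}\sum_{j\bmod A_2}e(Bj/A_2)+O(X^{1/2})=k(f)X^{3/2}+O(X^{1/2}).\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition:small t}]
Put $Y=X^{1/2}$, $c=qn$ and $b=b_{m_0,n}$. For $y\in\Z$ put $z=\sigma y+r^2$ and $y'=z/\sigma$. Then $f_1(y)=F(y')$ for a fixed polynomial $F(y')=Ay'^2+B'y'+C'$ with rational coefficients. Since $b(y)e(f_1(y)/c)$ is periodic modulo $c$ and $\int V=1$, unfolding gives
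\begin{align*}
\mathcal S(b,c)=\frac cY\int_0^1\sum_{y\in\Z}b(y)\,e\left(\frac{F(y')}c\right)V\left(\frac{y'+xc}Y\right)dx.
\end{align*}
We have
\begin{align*}
\frac{F(y')}c=\frac{F(y'+xc)}c-Ax^2c-2Axy'-B'x.
\end{align*}
Define
\begin{align*}
\Phi(a_1,a_2)=a_1w(a_1)V(a_2)\,e\left(\frac{Aa_2^2+B'a_2/Y+C'/X}{a_1}\right).
\end{align*}
Then
\begin{align}\label{eq:unfolded}
w(c/X)\mathcal S(b,c)=Y\int_0^1e(-B'x)\sum_{y\in\Z}b(y)\,e(-Ax^2c-2Axy')\,\Phi\left(\frac cX,\frac{y'+xc}Y\right)dx.
\end{align}
The function $\Phi$ is supported in $[1/2,5/2]\times[-1/2,1/2]$. It is the product of $w(a_1)$ and a function which stays in a bounded subset of $C_c^\infty(\R^2)$ as $X$ varies. Since $\widehat w(\xi)\ll(1+|\xi|)^{-1}(1+|\xi|/L)^{-3}$, we have $\|\Phi\|_\eps\ll L^{1+\eps}$.

Let $g_x$ be given by \eqref{eq:parabola}, and define $h_x$ and $u_x$ by
\begin{align*}
\begin{pmatrix}h_x&u_x\\0&1\end{pmatrix}=\diag(1,\sigma^{-1},1)\,g_x.
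\end{align*}
For $v=(n,z)$,
\begin{align*}
vh_x=\left(\frac cX,\frac{y'+xc}Y\right),\qquad vu_x=-Ax^2c-2Axy',\qquad\det h_x=\frac q{\sigma X^{3/2}}.
\end{align*}
Summing \eqref{eq:unfolded} over $n$, we see that the sum in the proposition equals
\begin{align}\label{eq:theta integral}
Y\int_0^1e(-B'x)\sum_{\substack{v=(n,z)\in\Z^2\\n>0\ \mathrm{odd}}}\pi(v)\lambda(v)e(vu_x)\Phi(vh_x)\,dx.
\end{align}
Here $\pi(n,z)=\rho_{m_0}^*((z-r^2)/\sigma)$ if $\gcd(n,s)=1$ and $z\equiv r^2\pmod\sigma$, otherwise $\pi(n,z)=0$.

Expand the two conditions in additive characters and use \eqref{eq:rho star}. This writes $\pi(v)=\sum_\beta\pi_\beta e(v\beta)$, a finite sum over columns $\beta\in(\sigma m_0)^{-1}\Z^2$, with $\sum_\beta|\pi_\beta|\ll m_0^{1/2}$. The factor $e(v\beta)$ replaces $u_x$ by $u_x+\beta$, and
\begin{align*}
\begin{pmatrix}h_x&u_x+\beta\\0&1\end{pmatrix}=Rg_x,\qquad R=u(\beta)\diag(1,\sigma^{-1},1).
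\end{align*}
The matrices $\sigma m_0R$ and $\sigma m_0R^{-1}$ are integral, so $H(Rg_x)\leq\sigma m_0H(g_x)$ by \eqref{eq:height left}. By Theorem~\ref{theorem:theta bound}, \eqref{eq:theta integral} is
\begin{align*}
\ll Y\,m_0^{3/2+\eps}\left(\frac{X^{3/2}}q\right)^{1/2}L^{1+\eps}\int_0^1H(g_x)^{1+\eps}dx.
\end{align*}
Lemma~\ref{lemma:parabola} completes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BEW} B.~C. Berndt, R.~J. Evans and K.~S. Williams, \emph{Gauss and Jacobi sums}, Wiley, New York, 1998.
\bibitem{BFG} D.~Bump, S.~Friedberg and D.~Ginzburg, Small representations for odd orthogonal groups, \emph{Int. Math. Res. Not.} (2003), no.~25, 1363--1393.
\bibitem{BG} D.~Bump and D.~Ginzburg, Symmetric square $L$-functions on $GL(r)$, \emph{Ann. of Math.} 136 (1992), 137--205.
\bibitem{CFS} J.~B. Conrey, D.~W. Farmer and K.~Soundararajan, Transition mean values of real characters, \emph{J. Number Theory} 82 (2000), 109--120.
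\bibitem{DI} W.~Duke and H.~Iwaniec, A relation between cubic exponential and Kloosterman sums, \emph{Contemp. Math.} 143 (1993), 255--258.
\bibitem{DR} A.~Dunn and M.~Radziwi{\l}{\l}, Bias in cubic Gauss sums: Patterson's conjecture, arXiv:2109.07463.
\bibitem{EM} N.~D. Elkies and C.~T. McMullen, Gaps in $\sqrt n$ mod $1$ and ergodic theory, \emph{Duke Math. J.} 123 (2004), 95--139.
\bibitem{FKS} Y.~Flicker, D.~Kazhdan and G.~Savin, Explicit realization of a metaplectic representation, \emph{J. Analyse Math.} 55 (1990), 17--39.
\bibitem{GP} S.~Gelbart and I.~Piatetski-Shapiro, Distinguished representations and modular forms of half-integral weight, \emph{Invent. Math.} 59 (1980), 145--188.
\bibitem{GRS} D.~Ginzburg, S.~Rallis and D.~Soudry, Cubic correspondences arising from $G_2$, \emph{Amer. J. Math.} 119 (1997), 251--335.
\bibitem{H} P.~E. Herman, On Patterson's conjecture: sums of quartic exponential sums, arXiv:1305.1243.
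\bibitem{Kab} A.~C. Kable, The tensor product of exceptional representations on the general linear group, \emph{Ann. Sci. \'Ecole Norm. Sup.} 34 (2001), 741--769.
\bibitem{Kap} E.~Kaplan, The double cover of odd general spin groups, small representations and applications, \emph{J. Inst. Math. Jussieu} 16 (2017), 609--671.
\bibitem{KP} D.~A. Kazhdan and S.~J. Patterson, Metaplectic forms, \emph{Publ. Math. IH\'ES} 59 (1984), 35--142.
\bibitem{Ku} T.~Kubota, \emph{On automorphic functions and the reciprocity law in a number field}, Kinokuniya, Tokyo, 1969.
\bibitem{LP} R.~Livn\'e and S.~J. Patterson, The first moment of cubic exponential sums, \emph{Invent. Math.} 148 (2002), 79--116.
\bibitem{Lo} B.~Louvel, On the distribution of cubic exponential sums, arXiv:1107.0197.
\bibitem{MR} Z.~Mao and S.~Rallis, On a cubic lifting, \emph{Israel J. Math.} 112 (1999), 221--248.
\bibitem{MaW} J.~Marklof and M.~Welsh, Bounds for theta sums in higher rank I, \emph{J. Analyse Math.} 150 (2023).
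\bibitem{MW} C.~M{\oe}glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge University Press, 1995.
\bibitem{P1} S.~J. Patterson, On the distribution of certain Hua sums, I and II, \emph{Asian J. Math.} 4 (2000) and 6 (2002).
\bibitem{P2} S.~J. Patterson, The asymptotic distribution of exponential sums, I, \emph{Experiment. Math.} 12 (2003), 135--153.
\bibitem{P3} S.~J. Patterson, The asymptotic distribution of exponential sums, II, \emph{Experiment. Math.} 14 (2005), 87--98.
\bibitem{PPS} S.~J. Patterson and I.~Piatetski-Shapiro, The symmetric-square $L$-function attached to a cuspidal automorphic representation of $GL_3$, \emph{Math. Ann.} 283 (1989), 551--572.
\bibitem{V} R.~C. Vaughan, \emph{The Hardy--Littlewood method}, second edition, Cambridge University Press, 1997.
\bibitem{We} A.~Weil, On some exponential sums, \emph{Proc. Nat. Acad. Sci. U.S.A.} 34 (1948), 204--207.
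\bibitem{Z} D.~Zagier, Modular forms whose Fourier coefficients involve zeta-functions of quadratic fields, in \emph{Modular functions of one variable VI}, Lecture Notes in Math. 627, Springer, 1977, 105--169.
\end{thebibliography}

\end{document}
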